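# The Fujita–Kato theorem on arbitrary open sets: endpoint data, dimension four, and sharp obstructions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Monniaux proved the Fujita–Kato theorem for the Navier–Stokes equations on every open subset of $\mathbb R^3$. We enlarge the known classes of initial data in dimension three, and we prove the theorem on every open subset of $\mathbb R^4$. Four is the last such dimension: for $n\ge5$ there are a bounded domain and a small smooth datum with no local solution in $C([0,T];L^n)$. In dimension three, a small smooth datum can generate a solution that is not in $L^p_{t,x}$ for any $p>6$. The underlying construction also disproves Xie's conjectured pointwise inequality for the Stokes operator, with any constant.

## 1. Setting and results

Let $\Omega\subset\mathbb R^n$ be open, $n\ge3$, and put $2^*=2n/(n-2)$. We consider
$$u'-\Delta u+(u\cdot\nabla)u+\nabla\pi=0,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0 .$$

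Let $H$ be the $L^2$ closure of the solenoidal test fields $C^\infty_{c,\sigma}(\Omega)$. As in [M], let $V=H\cap H^1_0$. Let $\dot V\subset L^{2^*}$ be its completion for the norm $\|\nabla\cdot\|_2$. For a matrix field $F\in L^2$, define $\nabla^*F\in V'$ by $\langle\nabla^*F,v\rangle=\sum\int F_{ij}\partial_iv_j$. The Stokes operator is $A=\nabla^*\nabla$. Its semigroup acts consistently on $H$ and $\dot V$, whose intersection is $V$.

For $F\in L^2(0,T;L^2)$ put $\mathcal SF(t)=\int_0^te^{-(t-s)A}\nabla^*F(s)\,ds$. This is the unique $w\in C([0,T];H)\cap L^2(0,T;V)$ with $w'+Aw=\nabla^*F$ and $w(0)=0$. It satisfies
$$\|w(t)\|_2^2+\int_0^t\|\nabla w\|_2^2\le\int_0^t\|F\|_2^2. \tag{1}$$

Write $a(t)=e^{-tA}u_0$. A *mild solution* is a field $u$ that lies in $L^4_{t,x}$ on bounded time intervals and satisfies $u=a+\mathcal S(u\otimes u)$.

A *weak solution* is a solenoidal $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1_0)$ such that, for each $\phi\in C^\infty_{c,\sigma}(\Omega)$ and almost every $t$,
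$$(u(t)-u_0,\phi)=\int_0^t(u\otimes u-\nabla u,\nabla\phi)\,ds. \tag{2}$$
No energy inequality is required. Mild solutions with $u_0\in H$ are weak solutions.

### Previous results

For arbitrary domains in $\mathbb R^3$, Sohr [So, Theorem V.4.2.2] and Monniaux [M] extended the theorem of Fujita and Kato [FK] for data in $D(A^{1/4})$. The best later results I know are the following.

* Haak and Kunstmann [HK] treat data in $(H,\dot V)_{1/2,\infty}$, with global existence for small data.
* Farwig and Sohr [FS] show that $u_0\in H$ has a local solution in $L^8_tL^4_x$ if and only if $a\in L^8_tL^4_x$.

The stronger $L^p$ theories assume boundary regularity. See [T, Sh] for Lipschitz domains in $\mathbb R^3$, and [FR] for uniformly $C^2$ domains in all dimensions $n\geq3$. I know of no Fujita–Kato theorem, or counterexample, for arbitrary domains when $n\ge4$.

Xie [X1] proved $\|v\|_\infty^2\le\frac1{2\pi}\|\nabla v\|_2\|\Delta v\|_2$ for the Dirichlet Laplacian on every open subset of $\mathbb R^3$. *Xie's conjecture* [X2, He] is the Stokes analogue
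$$\|v\|_\infty^2\le\tfrac1{3\pi}\|\nabla v\|_2\|Av\|_2. \tag{3}$$
It was proposed as a route to regularity theory in arbitrary domains. On bounded Lipschitz domains it holds with a constant depending on the domain [BS].

### New results

**Theorem 1 (endpoint data).** There is an absolute constant $\varepsilon_0>0$ with the following property. Let $\Omega\subset\mathbb R^3$ be open, $u_0\in H+\dot V$ and $0<T\le\infty$. Suppose that
$$\|e^{-tA}u_0\|_{L^{8,\infty}(0,T;L^4)}\le\varepsilon_0 .$$
Then there is a unique mild solution of norm at most $2\varepsilon_0$ in this space. It satisfies $u'\in L^2_{\rm loc}((0,T);V)$, $u\in C((0,T);\dot V\cap L^4)$, and
$$\|(u-a)(t)\|_2^2+\int_0^t\|\nabla(u-a)\|_2^2\le C\varepsilon_0^4t^{1/2}.$$

This covers the data of [M], [HK] and [FS]. On every nonempty $\Omega$ it also covers finite-energy data belonging to none of those classes (§2). For $u_0\in H$ the proofs work unchanged if $V$ is the $H^1$ closure of $C^\infty_{c,\sigma}$, as in [So, FS].

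**Theorem 2 (dimension four).** Let $\Omega\subset\mathbb R^4$ be open. Every $u_0$ in the critical space $D(A^{1/2})=V$ has, for some $T>0$, a unique mild solution. It belongs to $C([0,T];V)$, and $u'\in L^2_{\rm loc}((0,T];V)$. It is global if $\|\nabla u_0\|_2$ is below an absolute constant.

More generally, it suffices that $u_0\in H\cap L^4$ and
$$\|a(t)-u_0\|_4+t\|a'(t)\|_4\to0\qquad(t\to0). \tag{4}$$
In that case the continuity statement becomes $u-a\in C([0,T];V)$. The solution is global if $\sup_{t>0}(\|a\|_4+t\|a'\|_4)$ is below an absolute constant.

**Theorem 3 (obstructions).** For each $n\ge3$ there are a bounded connected open set $\Omega\subset\mathbb R^n$ and a datum $u_0\in\bigcap_kD(A^k)$, whose extension by zero is in $C^\infty(\mathbb R^n)$, with the following property. For no $T>0$ does a weak solution belong to $L^p((0,T)\times\Omega)$ when
$$p>6\quad(n=3),\qquad p>4\quad(n=4),\qquad p\ge n\quad(n\ge5). \tag{5}$$
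Any prescribed $C^k$ norm of $u_0$ can be made arbitrarily small.

Together with [M], Theorems 2 and 3 give the exact range of dimensions.

**Corollary.** Let $n\ge3$. The statement "on every open subset of $\mathbb R^n$, every $u_0\in D(A^{(n-2)/4})$ has a local weak solution in $C([0,T];L^n)$" is true if and only if $n\le4$.

The exponents $4$ and $6$ in (5) are sharp. For $n=4$ this follows from Theorem 2. For $n=3$, data in $V$ have local solutions in $C([0,T];V)\subset C([0,T];L^6)$, by iteration with the $(t-s)^{-3/4}$ kernel estimate of [M].

Theorem 3 rests on the following linear result. Here $A_G$ is the Stokes operator of $G$, and fields are extended by zero.

**Theorem 4.** Let $n\ge3$. There are a ball $B$ and a field $\varphi\in C^\infty_{c,\sigma}(B)$ with the following property. For every $\varepsilon>0$ there are arbitrarily small $r>0$, a ball $B'$ of radius $r$, and a smooth connected domain $G\subset B$ such that
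$$\int_{B'}|A_G^{-1}\varphi|\ge r^{1+n/2+\varepsilon}. \tag{6}$$
The domain $G$ contains $\operatorname{supp}\varphi$ and an inner collar of $\partial B$.

By Hölder's inequality, $v=A_G^{-1}\varphi$ satisfies $\|v\|_p\ge cr^{\varepsilon-\sigma}$, where $\sigma=n/2-1-n/p$ is positive for $p>2^*$. Every norm $\|A_G^kv\|_2$, $k\geq 0$, stays bounded. Hence **(3) is false with any domain-independent constant**. Moreover, no power of the Stokes operator controls an $L^p$ norm with $p>2^*$ uniformly in the domain.

### Standard tools

We use de Rham's theorem and local regularity for the steady Stokes system up to a smooth no-slip boundary. We also use the density of $C^\infty_{c,\sigma}$, in the Dirichlet norm, among solenoidal fields with zero boundary values on bounded Lipschitz domains and on the exterior of a ball (in the latter case, fields in $L^{2^*}$). See [G, Chapters III–V]. Finally, we use the following result [ADM, DRS].

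**(B)** On a bounded John domain, every $f\in C_c^\infty$ of mean zero equals $\operatorname{div}\psi$ for some $\psi\in C_c^\infty$ with $\|\nabla\psi\|_2\le C\|f\|_2$. The constant depends only on $n$ and the John constant.

## 2. Proof of Theorem 1

**Existence.** We run Kato's iteration, as in [So, HK, FS], in a weak-type norm. The spectral theorem and duality give
$$\|e^{-tA}\nabla^*F\|_2\le Ct^{-1/2}\|F\|_2,\qquad \|\nabla e^{-tA}\nabla^*F\|_2\le Ct^{-1}\|F\|_2 .$$
Since $\|v\|_4\le C\|v\|_2^{1/4}\|\nabla v\|_2^{3/4}$, it follows that
$$\|\mathcal S(u\otimes v)(t)\|_4\le C\int_0^t(t-s)^{-7/8}\|u(s)\|_4\|v(s)\|_4\,ds .$$
Put $X^q=L^{q,\infty}(0,T;L^4)$. The Hölder and Hardy–Littlewood–Sobolev inequalities in weak Lebesgue spaces give
$$\|\mathcal S(u\otimes v)\|_{X^q}\le C\|u\|_{X^8}\|v\|_{X^q},\qquad q=8,16. \tag{7}$$
The case $q=8$ gives existence and uniqueness by contraction. Since $\int_0^t\|u\|_4^4\le C\varepsilon_0^4t^{1/2}$, the energy bound follows from (1).

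**Regularity.** We may assume $T<\infty$. The field $v=tu$ solves $v=f+\mathcal S(u\otimes v)$, where
$$f(t)=ta(t)+\int_0^t(t-s)e^{-(t-s)A}\nabla^*(u\otimes u)\,ds .$$
The integral is bounded in $L^4$. So is $ta$, because $\|a'(t)\|_4\le C(u_0,T)t^{-11/8}$. By (7), the Neumann series for $v$ converges in $X^{16}$ as well as in $X^8$. Hence $u\in L^8(t_0,T;L^4)$ for every $t_0>0$.

Let $d=u(\cdot+h)-u$ and $z=(t-t_0)d$. These fields take values in $V$. Testing the equation for $z$ with $z$ gives
$$\frac d{dt}\|z\|_2^2+\|\nabla z\|_2^2\le C\|d\|_{V'}^2+C\big(1+\|u(t)\|_4^8+\|u(t+h)\|_4^8\big)\|z\|_2^2 .$$
Since $u'\in L^2(t_0,T;V')$, we have $\|d\|_{L^2(t_0,T-h;V')}=O(h)$. Gronwall's lemma gives $\|z\|_{L^2(t_0,T-h;V)}=O(h)$. Thus $u'\in L^2_{\rm loc}((0,T);V)$, and the continuity follows. ∎

**Comparison with the earlier classes.** The data of [FS] are covered because $L^8\subset L^{8,\infty}$. For $u_0\in(H,\dot V)_{1/2,\infty}$, interpolation gives $\|a'(t)\|_4\le Ct^{-9/8}\|u_0\|$, and $a(t)\to0$ in $L^6$ as $t\to\infty$. Hence $t^{1/8}\|a(t)\|_4\le C\|u_0\|$. For the large data of [M, HK], this quantity tends to zero with $t$, by density.

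To see that the enlargement is strict, choose disjoint balls $B(x_k,2^{-k})\subset\Omega$ for $k\ge k_0$. Let $\lambda_k=4^k$, fix $0\ne\chi\in C_c^\infty(B(0,1))$, and put
$$\psi_k=\lambda_k^{-3/8}\operatorname{curl}\big(\chi(2^k(x-x_k))\sin(\lambda_k\,x\cdot\mathbf e_1)\,\mathbf e_3\big).$$
Then
$$\|\psi_k\|_2\simeq\lambda_k^{-1/8},\quad \|\psi_k\|_{L^{3,\infty}}\simeq\lambda_k^{1/8},\quad\|\psi_k\|_4\simeq\lambda_k^{1/4},\quad\|(A-\lambda_k^2)\psi_k\|_2\le C\lambda_k^{11/8}.$$
Separating the cases $\mu\le\lambda^2/2$, $\mu\ge2\lambda^2$ and the remaining range, one checks that
$$t^{1/8}\mu^{3/8}|e^{-t\mu}-e^{-t\lambda^2}|\le C\lambda^{-3/2}|\mu-\lambda^2| .$$
The spectral theorem and the interpolated Sobolev inequality $\|v\|_4\le C\|A^{3/8}v\|_2$ therefore give
$$t^{1/8}\|e^{-tA}\psi_k-e^{-t\lambda_k^2}\psi_k\|_4\le C\lambda_k^{-1/8}.$$

Take $k_0$ large and $u_0=\sum\psi_k\in H$. Then $t^{1/8}\|a(t)\|_4$ is bounded above for all $t$, and bounded away from zero for small $t$. So small multiples of $u_0$ satisfy the hypothesis of Theorem 1 with $T=\infty$. However, $a\notin L^8(0,T;L^4)$ for any $T$. Also $u_0\notin(H,\dot V)_{1/2,\infty}$, because that space embeds in $(L^2,L^6)_{1/2,\infty}=L^{3,\infty}$.

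## 3. Proof of Theorem 2

In dimension four the kernel of §2 becomes $(t-s)^{-1}$, which is not integrable. We use (1) for a weighted time derivative instead. Such a weight also appears in the solution space of [M].

For $g$ such that $tg\in H^1(0,T;L^q)$ vanishes at $0$, put
$$|g|_q^2=\sup_{0<t\le T}\frac1t\int_0^t\|(sg)'\|_q^2\,ds .$$
Cauchy–Schwarz gives $\sup_t\|g(t)\|_q\le|g|_q$. The identity $(t\,u\otimes v)'=(tu)'\otimes v+u\otimes(tv)'-u\otimes v$ then gives
$$|u\otimes v|_2\le3|u|_4|v|_4. \tag{8}$$
Let $Y_T$ be the Banach space of such $V$-valued functions for which the norm $\|w\|_{Y_T}=|\nabla w|_2+T^{-1/2}|w|_2$ is finite. Sobolev's inequality gives $|w|_4\le C\|w\|_{Y_T}$.

**The linear estimate.** We claim that
$$\|\mathcal SF\|_{Y_T}\le6|F|_2. \tag{9}$$
Let $w=\mathcal SF$ and $F_1=F-\nabla w+(tF)'$. By (1), $\int_0^t\|F_1\|_2^2\le9t|F|_2^2$. Since $w'=\nabla^*(F-\nabla w)$, both $tw$ and $\int_0^t\mathcal SF_1$ solve
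$$W'+AW=w+\nabla^*(tF),\qquad W(0)=0 .$$
Hence $(tw)'=\mathcal SF_1$. A second use of (1) proves (9).

If $F_0\in L^2$ is independent of time, then
$$\|\mathcal SF_0\|_{Y_T}\to0\qquad(T\to0). \tag{10}$$
By (9) it suffices to prove this for $F_0\in C_c^\infty$. Then $f=\nabla^*F_0\in H$, and $(t\mathcal SF_0)'=\int_0^te^{-sA}f\,ds+te^{-tA}f$. This has $L^2$ norm $O(t)$ and Dirichlet norm $O(t^{1/2})$, which proves (10).

**Local existence.** For $u_0\in V$, condition (4) follows from the spectral theorem. So assume (4), which implies $|a-u_0|_4\to0$ as $T\to0$. We solve
$$w=\mathcal S(a\otimes a)+\mathcal S(a\otimes w+w\otimes a)+\mathcal S(w\otimes w) \tag{11}$$
in $Y_T$. By (8)–(10), the first term tends to zero as $T\to0$. For every $M>0$, the linear term has operator norm at most
$$C\big(|a-u_0|_4+\|u_01_{\{|u_0|>M\}}\|_4+MT^{1/2}\big),$$
so this norm also tends to zero. The bilinear term is bounded uniformly in $T$. Contraction gives a small solution $w$ for small $T$.

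Applying the same estimates to (11) on $(0,T')$ and absorbing the last two terms gives
$$\|w\|_{Y_{T'}}\le2\|\mathcal S(a\otimes a)\|_{Y_{T'}}\to0\qquad(T'\to0).$$
Thus $w\in C([0,T];V)$, and $u=a+w$ has the stated regularity.

**Uniqueness.** Let $v$ be another mild solution and $z=v-u$. Then $z\in L^2(0,T;V)$ and $z'\in L^2(0,T;V')$. The cancellation $(v\otimes z,\nabla z)=0$ gives
$$\tfrac12\tfrac d{dt}\|z\|_2^2+\|\nabla z\|_2^2=(z\otimes u,\nabla z).$$
Since $u\in C([0,T];L^4)$, it is the sum of a bounded field and a field that is uniformly small in $L^4$. The right side is therefore at most $\frac12\|\nabla z\|_2^2+C(u)\|z\|_2^2$. Hence $z=0$.

**Global existence.** By (8) and (9), $|\mathcal S(u\otimes v)|_4\le C|u|_4|v|_4$ with $C$ independent of $T$. So contraction works on $(0,\infty)$ when $|a|_4$ is small. Finally, $|a|_4\le\sup_t(\|a\|_4+t\|a'\|_4)$, and this is at most $C\|\nabla u_0\|_2$ when $u_0\in V$. ∎

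## 4. Proof of Theorem 4

We place a thin, highly branched tree in a uniform stream. The stream creates high pressures at its many small tips. We then make the tree hollow and pierce it at tips having nearly the same pressure. Their combined flux must pass through one small hole at the root.

Write $B_s=B(0,s)$. Let $u_E$ be the mean of $u$ over $E$, and let $\|\cdot\|_E$ be the $L^2(E)$ norm. Let $V_0(O)$ be the $H^1$ closure of $C^\infty_{c,\sigma}(O)$. For a subset $E$ of a ball $B''$, the Sobolev–Poincaré inequality gives
$$|u_E-u_{B''}|\le C|E|^{-1/2^*}\|\nabla u\|_{B''}. \tag{12}$$

### 4.1. Two lemmas

**Lemma 5.** If $O$ is open and $\Lambda$ is a line, then $C^\infty_{c,\sigma}(O\setminus\Lambda)$ is $H^1$-dense in $C^\infty_{c,\sigma}(O)$.

*Proof.* Write $x=(x',x_n)$ with $\Lambda=\{x'=0\}$. Identify a solenoidal test field with a closed $(n-1)$-form $\omega$. Since $n-1\ge2$, its pullback to $\Lambda$ vanishes. The homotopy formula for $(x',x_n)\mapsto(tx',x_n)$ therefore gives $\omega=d\eta$. The form $\eta$ is smooth and vanishes on $\Lambda$. It also vanishes at $x$ if the segment from $x$ to $(0,x_n)$ misses $\operatorname{supp}\omega$.

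Let $\chi_s=\chi(\log|x'|/\log s)$, where $\chi$ is smooth, $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For small $s$, the closed form $\omega-d(\chi_s\eta)$ has compact support in $O\setminus\Lambda$. The supports of $\chi_s\eta$ lie in a fixed bounded set, and
$$|\nabla^2(\chi_s\eta)|\le C1_{\{|x'|\le s\}}+\frac{C\,1_{\{s^2\le|x'|\le s\}}}{|x'|\,|\log s|}.$$
Hence $d(\chi_s\eta)\to0$ in $H^1$ as $s\to0$. ∎

**Lemma 6.** Given $R_0\ge10$ and $M,\delta>0$, there is $\tau\in(0,1/R_0)$ with the following property. Let $R\ge1/\tau$ and $0<b\le\tau$. Let $\Lambda$ be a ray from $0$, and put $K'=\overline B_1\cup\{\operatorname{dist}(\cdot,\Lambda)\le b\}$.

Suppose $u\in H^1(B_R)$ is solenoidal, vanishes on $K'$, and solves $\Delta u=\nabla\pi$ in $B_R\setminus K'$. Suppose also that $U=u_{B_{R_0}}\ne0$ and $\|\nabla u\|_{B_R}\le M|U|$. Then there are $z\in\partial B_1$ and $P\in\mathbb R$ such that
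$$\operatorname{dist}(z,\Lambda)\ge10\tau,\qquad |P|\ge\tau|U|,\qquad |\nabla u|+|\pi-P|\le\delta|P|\ \text{ on }\partial B_1\cap B(z,\tau).$$
Boundary values are taken from outside $B_1$.

*Proof.* Suppose there are counterexamples $(u_k,\pi_k)$ with $\tau_k\to0$. We may fix $\Lambda$ and assume $|U_k|=1$. A subsequence converges weakly in $H^1_{\rm loc}(\mathbb R^n)$ to a field $u\ne0$ with $\nabla u\in L^2$ and $u=0$ on $B_1$.

By Lemma 5, $u$ solves the Stokes system in the whole exterior of $\overline B_1$. Moreover, $u-\xi\in L^{2^*}$ for some constant vector $\xi$. Finite-energy solutions of this exterior problem are unique, by the density of test fields. So $\xi\neq0$, and $u$ is Stokes' flow past a sphere:
$$u=\xi-\frac n{2(n-1)}\Big(\frac{\xi}{|x|^{n-2}}+(n-2)\frac{(\xi\cdot x)x}{|x|^n}\Big)-\frac{n-2}{2(n-1)}\Big(\frac\xi{|x|^n}-n\frac{(\xi\cdot x)x}{|x|^{n+2}}\Big),$$
$$\pi=-\frac{n(n-2)}{n-1}\,\frac{\xi\cdot x}{|x|^n}.$$
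At the two poles $\pm\xi/|\xi|$ we have $\nabla u=0$, and $\pi$ takes nonzero values of opposite signs.

By local regularity, there are constants $c_k$ such that $\nabla u_k\to\nabla u$ and $\pi_k-c_k\to\pi$ uniformly on compact subsets of $\{|x|\ge1\}\setminus\Lambda$. After passing to a subsequence, one pole $z_0$ satisfies $c_k\pi(z_0)\ge0$ for all $k$. Put $P_k=c_k+\pi(z_0)$, so that $|P_k|\ge|\pi(z_0)|$.

Choose $z\in\partial B_1\setminus\Lambda$ so near $z_0$ that $|\nabla u(z)|+|\pi(z)-\pi(z_0)|<\delta|\pi(z_0)|/2$. Then $z$ and $P_k$ satisfy the conclusion for large $k$, a contradiction. ∎

### 4.2. The tree

The constants $C,c,C_1,C_2$ below depend only on $n$, and not on any of the parameters. The constants $C_1,C_2\ge1$ are those of Lemmas 7 and 8. We fix the following, in this order and depending only on $n$:

* a large $R_0\ge10$, and $\kappa=R_0^{2-n}$;
* $M=(2/\kappa)^{1/2}$, $\delta=1/(12C_2^2)$, and the corresponding $\tau$ of Lemma 6;
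* $R=2^kR_0\ge1/\tau$, with an integer $k\ge8C_1/\kappa$.

We will then choose $N$, $b$ and $h$, and finally let $m\to\infty$. Constants $C',c'$ may depend on every parameter except $h$ and $m$.

Choose $\psi_\xi\in C^\infty_{c,\sigma}(B_2)$, linear in $\xi\in\mathbb R^n$ and equal to $\xi$ near $\overline B_1$. Put
$$B=B_{2R},\qquad\zeta_\xi=\psi_\xi(\cdot/R),\qquad\zeta=\zeta_{\mathbf e_1},\qquad\varphi=-\Delta\zeta .$$

**One generation.** Choose unit vectors $y_1,\dots,y_N$ with $y_i\cdot\mathbf e_n\ge9/10$ and mutual distances at least $2d$, where $d=cN^{-1/(n-1)}$. Each $y_i$ is then at distance at least $d$ from the other lines $\mathbb Ry_l$. Define $\lambda$ by
$$N\lambda^{n-2}=\kappa .$$
Since $d/\lambda\to\infty$ as $N\to\infty$, we can fix $N$ so large that
$$10R\lambda\le d\le\tfrac12,\qquad\lambda^{2\varepsilon/n}\le(\kappa/5)^{1/2}. \tag{13}$$

Let $S=\bigcup_i\big(\overline B(y_i,2\lambda)\cup\mathbb Ry_i\big)$. There are fields $Z_\xi\in C^\infty_{c,\sigma}(B\setminus S)$, linear in $\xi$, such that
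$$\|\nabla(Z_\xi-\zeta_\xi)\|_2^2\le C\kappa|\xi|^2. \tag{14}$$
Indeed, for each basis vector $\xi$, subtract $\sum_i\psi_\xi((\cdot-y_i)/(2\lambda))$ from $\zeta_\xi$. This sum has energy at most $CN\lambda^{n-2}=C\kappa$. Then apply Lemma 5 once for each line.

The set $B_4\setminus S$ is connected. Fix smooth curves $\gamma_i$ in it from $3\mathbf e_1$ to $y_i+3\lambda\mathbf e_1$. Choose $0<b\le\tau$ so that the closed $2b$-neighbourhood of $S$ misses these curves and the supports of all the $Z_\xi$.

**Iteration.** For words $w$ in the letters $1,\dots,N$, put $x_\emptyset=0$ and $x_{wi}=x_w+\lambda^{|w|}y_i$. Let $K_{wi}$ be the closed $b\lambda^{|w|+1}$-neighbourhood of the segment $[x_w,x_{wi}]$. The solid tree is
$$K=\bigcup_{1\le|w|\le m}K_w\ \cup\bigcup_{|w|=m}\overline B(x_w,\lambda^m).$$
Words of length $m$ are *leaves*. The *coordinates of $w$* are $(x-x_w)/\lambda^{|w|}$.

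The part of $K$ descending from $w$ lies in $\overline B(x_w,2\lambda^{|w|})$. In particular, $K\subset\overline B_2$. Induction on $|w|$, using (13), gives three further facts.

1. The balls $B(x_w,R\lambda^{|w|})$ of one generation are disjoint. Those of the children of $w$ lie in $B(x_w,2\lambda^{|w|})$.
2. In the coordinates of $w\ne\emptyset$, the set $K\cap B_R$ consists only of the descending part and the incoming tube. In $B_R$, that tube is the closed $b$-neighbourhood of a ray $-\mathbb R_+y_i$.
3. In the coordinates of a word that is not a leaf, $K\cap B_R$ lies in the closed $b$-neighbourhood of $S$.

### 4.3. The stream reaches the leaves

Let $u\in V_0(B\setminus K)$ solve $-\Delta u+\nabla\pi=\varphi$. Equivalently, $u$ minimizes $\|\nabla(u-\zeta)\|_2$ in that space. Put
$$U_w=u_{B(x_w,R_0\lambda^{|w|})},\qquad I_j=\lambda^{j(n-2)}\sum_{|w|=j}|U_w|^2,\qquad E_j=\sum_{|w|=j}\|\nabla u\|^2_{B(x_w,R_0\lambda^j)} .$$

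**Lemma 7.** If $\kappa$ is small enough, depending only on $n$, then
$$I_{j+1}\ge\kappa\big(\tfrac12I_j-C_1E_j\big)\qquad(0\le j<m), \tag{15}$$
$$E_j\le C_1\kappa I_j+\frac{C_1}kE_{j-1}\qquad(1\le j<m). \tag{16}$$

*Proof.* We work in the coordinates of a word $w$ of length $j$.

Since $N(R_0\lambda)^{n-2}=1$, (12) gives $|U_{wi}-u_{B(y_i,d)}|\le C\sqrt N\|\nabla u\|_{B(y_i,d)}$. The balls $B(y_i,d)$ are disjoint, so the average of these differences over $i$ is at most $C\|\nabla u\|_{B_2}$. Next, the trace inequality on spheres and $Nd^{n-1}\simeq1$ give
$$\frac1N\sum_i|u_{B(y_i,d)}-u_{B_2}|\le\frac C{Nd^n}\int_{\{||x|-1|<d\}}|u-u_{B_2}|\le C\|\nabla u\|_{B_2}.$$
Also $|u_{B_2}-U_w|\le C\|\nabla u\|_{B_{R_0}}$ by (12). Therefore
$$\frac1N\sum_i|U_{wi}|^2\ge\Big|\frac1N\sum_iU_{wi}\Big|^2\ge\frac12|U_w|^2-C\|\nabla u\|_{B_{R_0}}^2 .$$
Rescaling and summing over $w$ proves (15).

For (16), recall that $R=2^kR_0$. One of the $k$ dyadic shells $\mathcal A=B_{2s}\setminus\overline B_s$ between $R_0$ and $R$ satisfies $\|\nabla u\|_{\mathcal A}^2\le k^{-1}\|\nabla u\|_{B_R}^2$.

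By fact 2, $\mathcal A\setminus K$ is a shell with one radial cylinder of radius $b\le s/10$ removed. These domains have uniformly bounded John constants: from any point, move away from the axis and toward the middle sphere simultaneously.

Let $\xi=u_{\mathcal A}$. Choose $\chi\in C_c^\infty(B_{2s})$ equal to $1$ near $\overline B_s$, with $|\nabla\chi|\le C/s$. We compare $u$ with
$$u+\chi(Z_\xi-u)-\psi,\qquad\text{where }\operatorname{div}\psi=\nabla\chi\cdot(Z_\xi-u)\text{ in }\mathcal A\setminus K .$$
The prescribed divergence has mean zero, because it equals $\operatorname{div}(\chi(Z_\xi-u))$. To justify the comparison, first replace $u$ by approximants in $C^\infty_{c,\sigma}(B\setminus K)$. By (B) and fact 3, the resulting competitors are also in $C^\infty_{c,\sigma}(B\setminus K)$. Then pass to the limit in the energy comparison.

The Poincaré and Sobolev inequalities and (14) give
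$$\|\nabla Z_\xi\|_{B_{2s}}+s^{-1}\|Z_\xi-u\|_{\mathcal A}\le C\big(\|\nabla u\|_{\mathcal A}+\sqrt\kappa\,|\xi|\big).$$
The field $\zeta$ is constant where $u$ was modified. Minimality therefore yields
$$\|\nabla u\|_{B_{2s}}^2\le Ck^{-1}\|\nabla u\|_{B_R}^2+C\kappa|\xi|^2 .$$
By (12), $|\xi|\le|U_w|+C\|\nabla u\|_{B_{2s}}$. For small $\kappa$ the resulting gradient term can be absorbed on the left. Rescaling, summing, and using fact 1 gives (16). ∎

Comparing $u$ with $Z_{\mathbf e_1}$ gives $\|\nabla(u-\zeta)\|_2^2\le C\kappa$. Hence $E_0\le C\kappa$ and $|U_\emptyset-\mathbf e_1|\le C\sqrt\kappa$. We take $R_0$ so large that $I_0\ge1/4$, $E_0\le I_0/(4C_1)$ and $\kappa\le1/(8C_1^2)$.

Suppose $j<m$ and $E_j\le I_j/(4C_1)$. By (15), $I_{j+1}\ge\kappa I_j/4$, and so $E_j\le I_{j+1}/(C_1\kappa)$. If $j+1<m$, then (16) gives
$$E_{j+1}\le\Big(C_1\kappa+\frac1{k\kappa}\Big)I_{j+1}\le\frac{I_{j+1}}{4C_1}.$$
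By induction,
$$I_m\ge\tfrac14(\kappa/4)^m,\qquad E_{m-1}\le I_m/\kappa. \tag{17}$$
The loss per generation is thus independent of $N$.

### 4.4. Leaves with nearly equal pressure

Put $z_*=-b\lambda\mathbf e_n$. In $B(z_*,b\lambda/2)$, the set $K$ coincides with $\overline B_{b\lambda}$. Since $\|\nabla u\|_2\le\|\nabla\zeta\|_2$, boundary regularity lets us normalize $\pi$ so that
$$|\nabla u|+|\pi|\le C'\quad\text{on }\partial K\cap B(z_*,b\lambda/4). \tag{18}$$

Call a leaf *good* if $U_w\ne0$ and $\|\nabla u\|^2_{B(x_w,R\lambda^m)}\le M^2\lambda^{m(n-2)}|U_w|^2$. By fact 1 and (17), the other leaves contribute at most $E_{m-1}/M^2\le I_m/2$ to $I_m$.

Apply Lemma 6 in the coordinates of each good leaf. Back in the original coordinates, we obtain points $z_w\in\partial B(x_w,\lambda^m)$ and numbers $P_w$ with $|P_w|\ge\tau\lambda^{-m}|U_w|$ and
$$|\nabla u|+|\pi-P_w|\le\delta|P_w|\quad\text{on }\partial K\cap B(z_w,\tau\lambda^m). \tag{19}$$
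In particular, $\sum_{\rm good}\lambda^{mn}P_w^2\ge c'(\kappa/4)^m$.

For large $m$, there are a nonempty set $J$ of good leaves and a number $P$ such that
$$|P|\ge m,\qquad|P_w-P|\le\delta|P|\quad(w\in J),\qquad|J|\lambda^{mn}P^2\ge\frac{c'}m(\kappa/4)^m. \tag{20}$$
If some $|P_w|\ge\lambda^{-mn/2}$, take that leaf alone. Otherwise, discard the leaves with $|P_w|<m$. They contribute at most $m^2(\kappa\lambda^2)^m=o((\kappa/4)^m)$ to the sum. The remaining values lie in at most $C'm$ intervals of constant sign and endpoint ratio $1+\delta$. The interval with the largest contribution gives (20).

### 4.5. Hollowing and piercing the tree

For $0<h\le\tau/2$, define $r$ by
$$r^n=|J|(h\lambda^m)^n .$$
Since $|J|\lambda^{mn}\le(N\lambda^n)^m\le\lambda^{2m}$, we have $r\le\lambda^{2m/n}$. Take $m$ so large that $r\le b\lambda/10$. The holes are
$$\Gamma_w=\partial K\cap B(z_w,h\lambda^m)\quad(w\in J),\qquad\Gamma_*=\partial K\cap B(z_*,r).$$
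Let $\Gamma$ be their union. Put $\Sigma=\partial K\setminus\Gamma$ and $O=B\setminus\Sigma$. Fluid now fills both the inside and the outside of the tree.

Let $\nu$ be the outer normal of $K$, and put $Q(v)=\int_{\Gamma_*}v\cdot\nu$. For $v\in C^\infty_{c,\sigma}(O)$, the divergence theorem gives
$$Q(v)=-\sum_{w\in J}\int_{\Gamma_w}v\cdot\nu,\qquad|Q(v)|\le\frac Cr\int_{K\cap B(z_*,2r)}|v|. \tag{21}$$
For the inequality, write $Q(v)=\int_Kv\cdot\nabla\chi$, with a cutoff $\chi\in C_c^\infty(B(z_*,2r))$ equal to $1$ on $B(z_*,r)$.

**Lemma 8.** There is $C_2=C_2(n)$ such that the following hold for a sufficiently small $h$, independent of $m$.

(a) Every $v\in C^\infty_{c,\sigma}(O)$ satisfies $\int_\Gamma|v|\le C_2r^{n/2}\|\nabla v\|_2$.

(b) Some $v\in C^\infty_{c,\sigma}(O)$ satisfies $|Q(v)|=1$ and $\|\nabla v\|_2\le C_2r^{-n/2}$.

*Proof.* (a) A hole with centre $z$ and radius $\rho$ lies on a sphere of radius at least $10\rho$. The field $v$ vanishes on the rest of that sphere within $B(z,2\rho)$. By the trace and Poincaré inequalities, the integral of $|v|$ over the hole is at most $C\rho^{n/2}\|\nabla v\|_{B(z,2\rho)}$. These balls are disjoint, and $\sum\rho^n=2r^n$. Cauchy–Schwarz gives (a).

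(b) Fix $\beta\in C_c^\infty(B_1)$ with integral one, and put $\beta_{x,s}(y)=s^{-n}\beta((y-x)/s)$. To a piecewise smooth path of balls $B(x(t),s(t))$, associate the field
$$y\longmapsto\int\Big(\dot x+\frac{\dot s}s(y-x)\Big)\beta_{x,s}(y)\,dt .$$
It is smooth and supported in the union of the balls. Its divergence is the initial bump minus the final bump. Its Dirichlet norm, which we call the cost of the path, is at most
$$C\int(|\dot x|+|\dot s|)\,s^{-1-n/2}\,dt .$$
A closed path thus gives a solenoidal field.

To cross a hole with centre $z$ and radius $\rho$, use the centres $z+t\nu(z)$ and radii $(\rho+|t|)/10$. Take $|t|\le\tau\lambda^m$ at a leaf, and $|t|\le b\lambda/4$ at the root. These balls meet $\partial K$ only inside the hole. The crossing carries unit flux and costs at most $C\rho^{-n/2}$, with $C$ depending only on $n$.

Let $s_j=b\lambda^{j+1}/2$. For each $w\in J$, form a closed path in four stages.

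1. Go from $0$ to $x_w$ along the segments of the tree. Use radius $s_j$ at the node of generation $j$, and interpolate in between.
2. Go radially through $\Gamma_w$ to the sphere of radius $3\lambda^m$ about $x_w$. Move along this sphere to $x_w+3\lambda^m\mathbf e_1$, staying at least $10\tau\lambda^m$ from the axis of the incoming tube. End with radius $s_m$. Outside the crossing, keep the radii between $c'\lambda^m$ and $\tau\lambda^m/5$.
3. Return to $3\mathbf e_1$ along the rescaled curves $\gamma_i$, again with radius $s_j$ at generation $j$.
4. Go along $\partial B_3$ to $-3\mathbf e_n$, and then along the axis through $\Gamma_*$ to $0$. Outside the crossing, keep the radii between $c'$ and $s_0$, and small enough to avoid $\partial K$.

All the balls lie in $O$. Let $v$ be the average over $w\in J$ of the resulting fields. Then $v\in C^\infty_{c,\sigma}(O)$ and $Q(v)=-1$.

Put $W=(|J|\lambda^{mn})^{-1/2}=h^{n/2}r^{-n/2}$, and note that $W\ge1$. Stage 4 contributes at most $Cr^{-n/2}+C'$ to $\|\nabla v\|_2$. The fields of stage 2 have disjoint supports, and each costs at most $(Ch^{-n/2}+C')\lambda^{-mn/2}$. Their average contributes at most $Cr^{-n/2}+C'W$.

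For stages 1 and 3, let $t_{w'}$ be the fraction of $J$ descending from a word $w'$ of length $j<m$. The steps between $w'$ and its children contribute a field supported in $B(x_{w'},5\lambda^j)$, of Dirichlet norm at most $C't_{w'}\lambda^{-jn/2}$. For fixed $j$ these balls are disjoint, and
$$\sum_{|w'|=j} t_{w'}^2\le\max_{|w'|=j} t_{w'}\le N^{m-j}/|J| .$$
Generation $j$ therefore contributes at most $C'(N\lambda^n)^{(m-j)/2}W$. Since $N\lambda^n=\kappa\lambda^2<1$, the sum over $j$ is at most $C'W$.

Altogether, $\|\nabla v\|_2\le(C+C'h^{n/2})r^{-n/2}$. Choose $h$ with $C'h^{n/2}\le1$. ∎

### 4.6. The flux through the root

Let $\tilde u\in V_0(O)$ solve the Stokes problem with right side $\varphi$. Since $u\in V_0(O)$, the difference $\tilde u-u$ represents, for the Dirichlet inner product, the functional
$$\ell(v)=(\varphi,v)-(\nabla u,\nabla v).$$
For $v\in C^\infty_{c,\sigma}(O)$, integration by parts in $B\setminus K$ gives
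$$\ell(v)=\int_\Gamma(\partial_\nu u-\pi\nu)\cdot v .$$
Only smooth parts of $\partial K$ meet the support of $v$, so this is justified.

By (19) and (20), $|\nabla u|+|\pi-P|\le3\delta|P|$ on each $\Gamma_w$. By (18) and (20), $|\nabla u|+|\pi|\le\delta|P|$ on $\Gamma_*$ for large $m$. Put $\mu=|P|r^{n/2}/C_2$. Then (21), Lemma 8(a) and the choice of $\delta$ give
$$|\ell(v)-PQ(v)|\le3\delta C_2|P|r^{n/2}\|\nabla v\|_2=\tfrac14\mu\|\nabla v\|_2 .$$
This inequality and the bound in (21) extend to $V_0(O)$.

Lemma 8(b) now gives $\|\ell\|\ge\frac34\mu$. Taking $v=\tilde u-u$, we obtain
$$|P|\,|Q(\tilde u-u)|\ge\|\ell\|^2-\tfrac14\mu\|\ell\|\ge\tfrac38\mu^2 .$$
Since $u=0$ on $K$, (21) and (20) imply
$$\int_{B(z_*,2r)}|\tilde u|\ge c|P|r^{n+1}\ge c'h^{n/2}m^{-1/2}(\kappa/4)^{m/2}\,r^{1+n/2}.$$
By (13), $r^\varepsilon\le(\kappa/5)^{m/2}$. So the right side strictly exceeds $(2r)^{1+n/2+\varepsilon}$ for large $m$. Also $r\to0$ as $m\to\infty$.

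It remains to smooth the domain. Fix such an $m$. Choose decreasing compact neighbourhoods $\Sigma_l\subset B_3$ of $\Sigma$, with smooth boundaries and intersection $\Sigma$. The spaces $V_0(B\setminus\Sigma_l)$ increase, and their union is dense in $V_0(O)$. The corresponding Stokes solutions therefore converge to $\tilde u$ in $H^1$, and the strict inequality persists for large $l$.

Let $G$ be the component of $B\setminus\Sigma_l$ containing $B\setminus B_3$. It contains $\operatorname{supp}\varphi$, so the solution vanishes on the other components. Renaming $2r$ as $r$ proves Theorem 4. ∎

## 5. Proof of Theorem 3

**Step 1: a lower bound on one smooth domain.** Let $p<\infty$ satisfy (5). Then $p>4$, $p\ge n$ and $\sigma=n/2-1-n/p>0$. Take $G$, $B'$ and $r$ from Theorem 4, and put $v=A_G^{-1}\varphi$. Let $f=r^{-1-n/2}1_{B'}\,v/|v|$, with $f=0$ where $v=0$. Then
$$\|f\|_{(2^*)'}\le C,\qquad\|f\|_{p'}\le Cr^\sigma .$$
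Let $g\in V_0(G)$ solve the Stokes problem with right side $f$. We have $\|\nabla g\|_2\le C$ and $(\varphi,g)=(f,v)\ge r^\varepsilon$.

Put $\alpha=r^{\sigma/2}$ and $T=r^{-\varepsilon}$. Let $u$ be any weak solution in $G$ with datum $\alpha\varphi$ and $X=\|u\|_{L^p((0,T)\times G)}<\infty$. Since $u\in L^4_{t,x}$ and $G$ is smooth, $u'\in L^2(0,T;V')$ and the energy equality holds. With the Poincaré inequality in $B$, it gives
$$\|u(T)\|_2\le C\alpha e^{-cT},\qquad\|\nabla u\|_{L^2_{t,x}}\le C\alpha .$$
Test the equation with $g$, and use $\|u\otimes u\|_2\le C\|u\|_n\|\nabla u\|_2$. This gives
$$\alpha r^\varepsilon\le(u(T),g)+\int_0^T(f,u)-\int_0^T(u\otimes u,\nabla g)\le C\alpha e^{-cT}+CTX(r^\sigma+\alpha).$$
Since $r^\sigma\le\alpha$, for small $r$ we obtain
$$X\ge cr^{2\varepsilon}>r^{3\varepsilon}. \tag{22}$$

**Step 2: rescaling.** Take $p_j\downarrow2^*$ with $p_j>2^*$ if $n\le4$, and $p_j=n$ if $n\ge5$. Let $\sigma_j$ be the corresponding exponents. Apply Step 1 with $\varepsilon_j=\sigma_j/(24jp_j)$ and a small $r_j$. Put $\rho_j=r_j^{\sigma_j/(4j)}$, which we may make as small as we wish.

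Rescale by $u\mapsto\rho_j^{-1}u(t/\rho_j^2,x/\rho_j)$. We obtain a smooth domain $G_j\subset\rho_jB$, a time $T_j=\rho_j^2r_j^{-\varepsilon_j}\le\rho_j$, and the datum
$$\varphi_j=\rho_j^{2j-1}\varphi(\cdot/\rho_j).$$
By (22), every weak solution in $G_j$ with this datum satisfies
$$\int_0^{T_j}\!\!\int_{G_j}|u|^{p_j}>\rho_j^{n+2-p_j}\rho_j^{1/2}\ge\rho_j^{n-3/2}. \tag{23}$$

**Step 3: a small window does not destroy the bound.** Fix $j$ and a point $x_*\in\partial(\rho_jB)$. We claim that there is $s>0$ such that the integral in (23) exceeds $\rho_j^{n-3/2}$ for every solenoidal $u$ with these properties:

* $u$ satisfies (2) in $G_j$ with datum $\varphi_j$;
* its norm in $L^\infty(0,T_j;L^2(G_j))\cap L^2(0,T_j;H^1(G_j))$ is at most $j$;
* its trace vanishes on $\partial G_j\setminus B(x_*,s)$.

Otherwise, take counterexamples $u_l$ with $s_l\to0$. A subsequence converges weakly to a field $u$ with zero trace on all of $\partial G_j$.

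Let $(\phi_i)\subset C^\infty_{c,\sigma}(G_j)$ be dense in $H(G_j)$. For each $\eta>0$ there is $k$ such that
$$\|v\|_2\le\eta\|v\|_{H^1}+k\sum_{i\le k}|(v,\phi_i)|$$
for all solenoidal $v\in H^1(G_j)$ with zero trace outside $B(x_*,1/k)$. If not, Rellich's theorem would give a nonzero solenoidal field in $H^1_0(G_j)$ orthogonal to every $\phi_i$, which is impossible.

By (2), each function $(u_l,\phi_i)$ is bounded in $H^1(0,T_j)$, so it converges strongly in $L^2(0,T_j)$. Applying the last inequality to $u_l-u$ shows that $u_l\to u$ in $L^2_{t,x}$. Hence $u$ is a weak solution in $G_j$. By lower semicontinuity it violates (23). This proves the claim.

**Step 4: assembly.** Choose $\rho_j\le2^{-j}$ so small that the slab $(0,1)^{n-1}\times(2^{-j-1},2^{-j})$ contains $\lceil\rho_j^{1-n}\rceil$ disjoint closed translates of $\rho_j\overline B$.

Remove these balls from the cube $(0,1)^n$, for all $j\ge j_0$. In each of them, put back a translate of $G_j$. Join it to the outside by adding a ball about the corresponding point $x_*$. Take this window small enough for Step 3, and so small that it stays in the cube, misses the other removed balls, and meets its own only in the collar. The resulting set $\Omega$ is bounded, open and connected.

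Let $u_0$ be the sum of the translates of the fields $\varphi_j$. The sum of the terms of level $j$ has $C^k$ norm at most $C_k\rho_j^{2j-1-k}$. So the series converges in every $C^k(\mathbb R^n)$, and any prescribed $C^k$ norm is small when $j_0$ is large. The partial sums lie in $C^\infty_{c,\sigma}(\Omega)$, where $A=-\Delta$. Hence $u_0\in D(A^k)$ for every $k$.

Suppose a weak solution $u$ belongs to $L^p((0,T)\times\Omega)$, with $p$ as in (5). For large $j$ we have $p_j\le p$ and $T_j<T$, and the energy norm of $u$ is at most $j$. Step 3 then applies to the restriction of $u$ to each copy of $G_j$. Summing over the copies gives
$$\int_0^T\!\!\int_\Omega|u|^{p_j}\ge\rho_j^{1-n}\rho_j^{n-3/2}=\rho_j^{-1/2}\to\infty .$$
But the left side is bounded, because $p_j\le p$, the sequence $(p_j)$ is bounded, and $\Omega$ has finite measure. This contradiction proves Theorem 3. ∎
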